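# A universal right-angled Artin group for closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a single right-angled Artin group contains a finite index subgroup of the fundamental group of every closed hyperbolic 3-manifold. The embeddings can be taken to be quasi-isometric. It follows that all of these groups virtually embed in one group $SL_d(\mathbb Z)$ and in one pure braid group, and that they virtually act geometrically on CAT(0) cube complexes of bounded dimension. The proof thins out an equidistributed Kahn–Markovic surface by a subcritical percolation process, and then imitates this process in finite covers.

## 1. Introduction

This article proves a uniform version of the theorem that closed hyperbolic 3-manifold groups virtually embed in right-angled Artin groups.

For a finite simplicial graph $\Gamma$, the *right-angled Artin group* $A(\Gamma)$ is generated by the vertices of $\Gamma$, with the relations that adjacent vertices commute. A group *virtually embeds* in $A$ if one of its finite index subgroups is isomorphic to a subgroup of $A$.

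Two themes of Kim and Koberda's paper [KK13] meet here. The first is the question, open when they wrote, whether closed hyperbolic 3-manifold groups virtually embed in right-angled Artin groups. The second is universality. They showed that no two-dimensional right-angled Artin group contains all the others, the obstruction being the chromatic number.

Agol [Ag13] answered the first question, building on [KM12, BW12, HW08] and on work of Wise. His target group is built from the hyperplanes of a special cube complex. It depends on the manifold, and the construction gives no uniform bound on its chromatic number, or even on its dimension. For surfaces one target suffices, since the group $A(C_5)$ of the pentagon contains a closed hyperbolic surface group [SDS89]. Koberda [Ko26] has shown that the groups $A(C_n)$ with $n\ge5$ contain no finite volume hyperbolic 3-manifold group.

**Question 1.** Is there a right-angled Artin group in which every closed hyperbolic 3-manifold group virtually embeds?

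The answer is yes, and the graph is easy to describe.

**Definition 1.** Let $N\ge1$. A *type* is a subset of $\{1,\dots,N\}$ with one or two elements. Two types are *nested* if one contains the other, equality being allowed. The graph $\Gamma_N$ has two vertices $a_I,b_I$ for each type $I$. Two vertices are adjacent if and only if their types are not nested.

**Theorem 2.** *There is an integer $N$ with the following property. For every closed hyperbolic 3-manifold $M$, some finite index subgroup of $\pi_1M$ admits an injective homomorphism to $A(\Gamma_N)$ which is a quasi-isometric embedding.*

Passing to finite index is necessary, because nontrivial finitely generated subgroups of right-angled Artin groups have infinite abelianization. The value of $N$ given by the proof is very large, and we do not estimate it.

**Corollary 3.** *Every word-hyperbolic fundamental group of a compact 3-manifold virtually embeds in $A(\Gamma_N)*\mathbb Z$.*

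**Corollary 4.** *There is an integer $d$ such that every closed hyperbolic 3-manifold group virtually embeds in $SL_d(\mathbb Z)$, and also in the pure braid group on $d$ strands.*

**Corollary 5.** *There is an integer $d$ such that every closed hyperbolic 3-manifold group has a finite index subgroup which acts freely on a product of $d$ simplicial trees, and which acts properly and cocompactly on a CAT(0) cube complex of dimension at most $d$.*

With $d$ depending on the manifold, Corollaries 4 and 5 follow from [BW12, Ag13, KK15]. For particular manifolds, embeddings in braid groups appear in [CW07], and embeddings in $SL_d(\mathbb Z)$ with small $d$ in [ADLM25]. Wu and Ye [WY26] give a uniform bound on the virtual linear degree over $\mathbb C$ of closed nongeometric graph manifold groups. We know of no earlier uniform bound in Corollary 4 or 5. Our argument does not treat cusped manifolds.

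The proof starts from a nearly geodesic, equidistributed surface in $M$. Such surfaces were used for cubulation by Brody and Reyes [BR24]. The lifts of the surface to $\mathbb H^3$ may be arbitrarily dense, so we keep a random subfamily whose density is a small absolute constant. We then keep a sparse random set of the complementary cells. This second step is needed because a geodesic can follow a surface forever, whereas it leaves a random cell at a definite rate. The chosen cells do not percolate, so the boundary of their union crosses a given long geodesic segment essentially, with high probability.

The main difficulty is to make these random objects periodic. A periodic imitation has rare defects. We show that the geodesics which meet only defects have very small entropy, so that subsequent periodic choices can handle all of them at once. Random colorings of walls also occur in [Ag13], where the number of colors depends on the group.

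Section 2 collects background. The random model is defined in Section 3, and the percolation estimates are proved in Sections 4 and 5. Section 6 makes the model periodic. Theorem 2 is proved in Section 7 and the corollaries in Section 8.

## 2. Background material

Write $\mathbb H=\mathbb H^3$ and $G=\pi_1M$, and let $O(x,s)$ be the closed ball of radius $s$ about $x$. A constant is *absolute* if it does not depend on $M$. The letter $c$ denotes positive absolute constants, and $C$ denotes constants that may depend on $M$. Families of sets are indexed families, so distinct members may coincide as sets.

### 2.1. Words in right-angled Artin groups

Any word can be brought to minimal length by swapping consecutive letters whose vertices are adjacent, and deleting consecutive inverse letters [HM95]. Fix such a process, and call two letters *partners* if they are deleted together. Letters with non-adjacent vertices never change order, which gives the following.

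**(P)** Suppose that a letter lies between two partners $v^{\pm1}$, and that its vertex is not adjacent to $v$ (it may equal $v$). Then it has a partner, which also lies between them.

### 2.2. Hyperbolic 3-manifolds

We use two deep results.

**Theorem 6** ([Ag13, HW08]; see [AFW15]). *The group $G$ embeds in $GL_d(\mathbb Z)$ for some $d$. Each quasiconvex subgroup of $G$ is a retract of a finite index subgroup. Each finitely generated subgroup of $G$ is separable.*

**Theorem 7** ([AA23, Theorem 1.1] and [Se16, Theorem A]; see also [KM12, La21]). *If $M$ is orientable, there is a sequence of closed, connected, orientable, quasi-Fuchsian minimal surfaces immersed in $M$ with the following properties. Their principal curvatures tend uniformly to zero, and their normalized area measures on the bundle of tangent 2-planes of $M$ converge weakly to Haar measure.*

### 2.3. Slabs

A *line* is a unit speed geodesic $\gamma:\mathbb R\to\mathbb H$. Let $\pi_\gamma:\mathbb H\to\mathbb R$ be the parameter of the nearest point projection. The *slab* of an interval $[a,b]$ is the convex set $\pi_\gamma^{-1}[a,b]$. Its *sides* are $\{\pi_\gamma\le a\}$ and $\{\pi_\gamma\ge b\}$. A set *spans* $[a,b]$ if it meets both sides. It *cuts* $[a,b]$ if it meets neither side but meets every path between them.

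Use the upper half-space model, with $\gamma$ the vertical axis and $\gamma(u)=(0,1)$. The *shadow* of a set is its vertical projection to $\mathbb R^2$, and its *height* is the supremum of the heights of its points. Since geodesics are semicircles or vertical lines, a convex set of height $s$ has a shadow of diameter at most $2s$.

Fix an absolute $r\ge3$ such that $O(\gamma(u),r)$ contains every point of the slab of $[u-2,u+2]$ of height at least $1/100$. The preceding remark gives:

**(S)** A convex set which meets the slab of $[u-1,u+1]$ and misses $O(\gamma(u),r)$ lies in the slab of $[u-2,u+2]$ and has height at most $1/100$.

## 3. Walls and cells

**Lemma 8.** *There is an absolute constant $\alpha\ge2$ with the following property. After replacing $M$ by a finite cover, there are a number $D\ge1$ and a locally finite, $G$-invariant family $\mathcal W$ of co-oriented, properly embedded planes in $\mathbb H$, called walls, with finitely many orbits, such that:*

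1. *The closed 1-neighborhoods $W^{\pm}$ of the two components of $\mathbb H\smallsetminus W$ are convex. The complement of the carrier $\overline W=W^+\cap W^-$ has exactly two components, namely $W^\pm\smallsetminus\overline W$.*
2. *Each ball of radius $r$ meets at most $\alpha D$ carriers, and the corresponding walls lie in distinct $G$-orbits.*
3. *Each interval of length 10 on each line is cut by at least $D$ carriers.*
4. *For some $d$, there are a representation $G\to GL_d(\mathbb Z)$ and an equivariant injection $v:\mathcal W\to\mathbb Z^d$.*

*Proof.* We may assume that $M$ is orientable. Take a surface $S$ far along the sequence in Theorem 7, and let $\mathcal W=G/\pi_1S$ index its lifts. Since the principal curvatures are small, each lift is a properly embedded plane whose normal exponential map is a diffeomorphism [Uh83]. A principal curvature $y$ becomes $(\tanh1+y)/(1+y\tanh1)>0$ on a parallel surface at distance one. This proves (1).

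Put $D_0=\operatorname{area}(S)/\operatorname{vol}(M)$. Let $f\ge0$ be a nonzero, continuous, compactly supported function on the bundle of tangent planes of $\mathbb H$. Along the sequence,
$$D_0^{-1}\sum_{W\in\mathcal W}\int_W f\circ g$$
converges to a positive number depending only on $f$. The convergence is uniform in $g\in\operatorname{Isom}(\mathbb H)$, because $G$ is cocompact. A wall whose carrier meets $O(x,r)$ has area at least $\pi$ in $O(x,r+2)$. So there are at most $cD_0$ such walls.

When the principal curvatures are small, the intrinsic geodesics of a wall are uniformly close to geodesics of $\mathbb H$. Suppose that some tangent plane of $W$ is sufficiently close to the plane orthogonal to $\gamma$ at $\gamma(5)$. Then $W$ lies in the slab of $[3,7]$ and meets $\gamma$ exactly once, transversely. Hence $\overline W$ cuts $[0,10]$. Each wall has area at most $c$ in a unit ball, so there are at least $c'D_0$ such walls, with $c'>0$ absolute. Taking $D=\max\{1,c'D_0\}$ gives (3) and the first part of (2).

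For (4), regard $G$ as a group of integer matrices, and let $\varrho:G_0\to\pi_1S$ be a retraction from a finite index subgroup. Let $G_0$ act on integer matrices by $g\cdot X=gX\varrho(g)^{-1}$. The stabilizer of the identity matrix is $\pi_1S$. Inducing to $G$ gives an integral vector with the same stabilizer.

There are finitely many $G$-orbits of pairs of distinct walls whose carriers meet a common ball of radius $r$. Choose a prime modulo which $v$ distinguishes the two walls in each such pair. Replacing $G$ by the kernel of the representation modulo this prime completes (2). ∎

Separating subgroups through a linear representation and reduction modulo primes is a familiar device; compare [LMP17].

By residual finiteness we may also assume that $M$ has injectivity radius greater than one. Let $V\subset\mathbb H$ be the preimage of a maximal 1-separated subset of $M$. Then $V$ is $G$-invariant, 1-separated and 1-dense.

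Let $\rho\le1/(4\alpha)$ be a small positive absolute constant, to be fixed in Lemma 17. Put $q=\lceil D/\rho\rceil$, so that $\rho/2\le D/q\le\rho$. Let $J$ be the finite set of $G$-invariant functions $\mathcal W\to\mathbb Z/q$.

**Definition 9.** A *labeling* is an arbitrary function $\lambda:\mathcal W\to\mathbb Z/q$. For $j\in J$, put
$$\omega_j=\{W\in\mathcal W:\lambda(W)=j(W)\}.$$
A *cell* of $\lambda$ is a pair $(j,e)$, with $j\in J$ and $e:\omega_j\to\{\pm1\}$, such that $\bigcap_{W\in\omega_j}W^{e(W)}$ is nonempty. We regard the cell as this closed convex set, and call it a cell of $\omega_j$.

A *configuration* is a labeling together with a set of its cells, called the *chosen* cells. In the *random configuration*, the labels are independent and uniform, and then each cell is chosen independently with probability $\rho/|J|$.

The group $G$ acts on configurations and preserves this distribution. When we treat $\omega_j$ as a family of convex sets, we mean the family of carriers. By Lemma 8(1), a cell of $\omega_j$ cannot span an interval which is cut by a member of $\omega_j$.

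Let $T\subset\mathbb H$ be compact and connected. If $\overline W$ misses $T$, then $T$ lies in one of $W^\pm$ and misses the other. So a cell which meets $T$ is specified by $j$ and by its signs on the members of $\omega_j$ which meet $T$. We call these data its *name* on $T$. The name determines the intersection of the cell with $T$. The *trace* of a configuration on $T$ consists of the labels of the walls whose carriers meet $T$, and the names of the chosen cells which meet $T$.

The reason for using all $j\in J$ at once is that the next lemma holds for every labeling.

**Lemma 10.** *Let $\lambda$ be any labeling and $O$ a ball of radius $r$. The proportion of $j\in J$ for which a member of $\omega_j$ meets $O$ is at most $1/4$. At most $2|J|$ cells meet $O$.*

*Proof.* Let $m_j$ be the number of members of $\omega_j$ which meet $O$. Take $j$ uniformly at random. By Lemma 8(2), $m_j$ is binomial, with at most $\alpha D$ trials of probability $1/q$. So its mean is at most $\alpha\rho\le1/4$, and the mean of $2^{m_j}$ is at most $(1+1/q)^{\alpha D}\le2$. At most $2^{m_j}$ cells of $\omega_j$ meet $O$. ∎

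## 4. Percolation of convex sets

Scale invariant random families of sets do not percolate at low intensity [CCD88, BC10]. We adapt the renormalization argument behind this fact to obtain a deterministic criterion, which can be checked inside balls of a fixed radius. The absolute constant $c_0$ below is specified in the proof of Lemma 12.

**Definition 11.** Let $\mathcal A$ be a locally finite family of closed convex subsets of $\mathbb H$, and let $n\ge30$ be an integer. For $m\ge1$, an *$m$-crowd* is a path of length at most $c_0m$, together with $m$ distinct members of $\mathcal A$ which meet it. The crowd is *$n$-local* if the path stays within $c_0n$ of its starting point.

The family is *$n$-dilute* if it has no $n$-local $m$-crowd with $m\ge n^2$. It is *$n$-clear* at the parameter $u$ of a line $\gamma$ if:

- (i) no member meets $O(\gamma(u),r)$; and
- (ii) there is no $n$-local crowd whose path starts at $\gamma(u)$ and lies in the slab of $[u-1,u+1]$, and whose members all miss $O(\gamma(u),r)$.

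**Lemma 12.** *For $i=1,2$, let $\mathcal A_i$ be $n_i$-dilute and $n_i$-clear at $u$. Then no component of the union of the members of $\mathcal A_1$ and $\mathcal A_2$ spans $[u-1,u+1]$.*

*Proof.* Suppose otherwise. Components are path connected, so the union contains a path which crosses the slab of $[u-1,u+1]$ while staying inside it. Finitely many members meet this path. In the coordinates of Section 2.3, they have height at most $1/100$, by (S).

Put $s_i=100^{-i-1}$. We build a binary tree. A node of depth $i$ will be a subpath with two properties:

- its shadow starts at a point $z$ and ends on first reaching distance $s_i$ from $z$;
- every member meeting it has height at most $s_i$.

For the root, start at a point of the path on the unit hemisphere. If a node of depth $i$ meets a member of height greater than $s_{i+1}$, declare it a leaf and assign that member to it. Otherwise give it two children, starting where its shadow first reaches the distances $s_i/3$ and $2s_i/3$ from $z$. The tree is finite, since only finitely many members are involved.

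The starting shadows of distinct nodes of depth $i$ are more than $30s_i$ apart. The member assigned to a leaf has its shadow within $3s_i$ of $z$. So distinct leaves of the same depth are assigned distinct members.

Represent a node by the point $(z,s_i)\in\mathbb H$. This point is within an absolute distance of the point representing its parent, or of $\gamma(u)$ in the case of the root. For a leaf, it is also within an absolute distance of a point of height greater than $s_{i+1}$ in the assigned member. All these points lie in the slab of $[u-1,u+1]$.

Hence there is an absolute $c_1$ with the following property. A subtree with $t$ nodes and depth at most $n$ has a tour, starting at its top node and visiting its assigned members, which has length at most $c_1t$, stays within $c_1n$ of its start, and lies in the slab. If the top node is the root, the tour may start at $\gamma(u)$. Put $c_0=48c_1$.

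Let $t_i$ be the number of nodes of depth $i$. Let $p$ be the least depth at which at least a quarter of the nodes are leaves. Then $t_{i+1}\ge\frac32t_i$ for $i<p$, so there are at most $3t_p$ nodes of depth at most $p$. Mark at least $t_p/8$ leaves of depth $p$ whose members all come from one of the two families, and let $n$ be the scale of that family.

If $p\le n$, a tour of the nodes of depth at most $p$ contradicts (ii).

If $p>n$, divide the nodes of depths $p-n,\dots,p$ into $t_{p-n}\le(2/3)^nt_p$ subtrees. The subtrees with fewer than $n^2$ marks contain fewer than $t_p/16$ marks altogether, since $n\ge30$. So do the subtrees in which less than $1/48$ of the nodes are marked. Some subtree therefore has $m\ge n^2$ marks and at most $48m$ nodes. Its tour contradicts diluteness. ∎

**Lemma 13.** *There is an absolute $c_2$ with the following property. Keep the members of a family independently at random, so that each ball of radius $r$ meets at most $\mu$ kept members in expectation. Then the kept family has an $m$-crowd starting in a given unit ball with probability at most $(c_2\mu)^m$.*

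*Proof.* The path of such a crowd is covered by the balls of radius 2 about a sequence of $\lceil c_0m\rceil+1$ points of $V$. The first point is within 2 of the center of the given ball, and consecutive points are within 3 of each other. There are at most $c^m$ such sequences. For each, the expected number of $m$-element sets of kept members meeting the union of the balls is at most $(cm\mu)^m/m!$. ∎

Lemma 13 applies with $\mu=\alpha\rho$ to each $\omega_j$ in the random configuration. By Lemma 10, it also applies with $\mu=\alpha\rho$ to the chosen cells, conditionally on any labeling. We require $c_2\alpha\rho\le1/2$. In both cases, (ii) then fails at a given place with probability at most $2c_2\alpha\rho$.

A configuration is *$n$-dilute* if its family of chosen cells and all of its families $\omega_j$ are $n$-dilute.

## 5. Blocks and routes

Let $h>r$ be a large multiple of 10 and let $\nu$ be a large integer. Both will be absolute. Put $L=6h(\nu+3)$.

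A *block* is a pair $B=(x,y)$ of points of $V$ with $|d(x,y)-L|\le2$. Let $\gamma_B$ be the line which passes through $x$ at time zero and then through $y$, and let $\pi_B$ be its projection. The *slab of $B$* is $\pi_B^{-1}[h,L-h]$. Consider the parameters $6h,12h,\dots,6h(\nu+2)$ on $\gamma_B$. We call the first and last of them the *gates*, and the other $\nu$ the *stations*.

A *route* of length $t$ is a sequence $(x_0,\dots,x_t)$ for which there is a line $\gamma$ such that each $x_i$ is the unique point of $V$ nearest to $\gamma(iL)$. We say that the route *follows* $\gamma$. Its $i$th block is $(x_i,x_{i+1})$, for $0\le i<t$. Consecutive terms of a route form a route. There is a constant $\Delta\ge2$, depending only on $L$, such that at most $\Delta^t$ routes of length $t$ start at a given point.

A *fan* is a list $\sigma_1,\dots,\sigma_K$ of routes of equal length with a common origin $x$. Let $y_a$ be the end of $\sigma_a$. Using the Gromov product, put
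$$b_{aa'}=\lfloor (y_a|y_{a'})_x/L\rfloor .$$
The $i$th block of $\sigma_a$ is *fresh* if $i>b_{aa'}$ for all $a'<a$, and $i\ne b_{aa'}$ for all $a'>a$. When $K=1$, every block is fresh.

**Lemma 14.** *The following hold once $h$ exceeds an absolute constant.*

1. *Let $B$ be the $i$th block of a route following $\gamma$. If $\pi_\gamma(z)\le iL+h/2$, then $\pi_B(z)<h$. If $\pi_\gamma(z)\ge(i+1)L-h/2$, then $\pi_B(z)>L-h$.*
2. *The fresh blocks of a fan have pairwise disjoint slabs.*
3. *At most $c(t+1)^8$ routes of length $t$ have a given pair of endpoints.*

*Proof.* The product $(z|y)_x$ is 1-Lipschitz in each variable. Up to an error depending only on $\mathbb H$, it is the distance from $x$ to the point of $[x,y]$ nearest to $z$. So the numbers $\pi_B(z)$ and $\pi_\gamma(z)-iL$, truncated to $[0,L]$, are both within such an error of $(z|x_{i+1})_{x_i}$. This proves (1), and hence (2) for blocks on the same route.

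Suppose that $z$ lies in the slabs of fresh blocks of $\sigma_a$ and $\sigma_{a'}$, with indices $i$ and $i'$, where $a\neq a'$. By (1), $(z|y_a)_x$ lies in $[iL+h/3,(i+1)L-h/3]$, and similarly for $a'$. Since $i,i'\ne b_{aa'}$, both products differ from $(y_a|y_{a'})_x$ by at least $h/3$. By hyperbolicity, the two smallest of these three products differ by a bounded amount. This forces $i=i'<b_{aa'}$, contrary to freshness.

For (3), convexity of the distance function puts $x_i$ within 2 of the point dividing $[x_0,x_t]$ in the ratio $i:t-i$. So there are at most $c$ candidates for $x_i$. In the hyperboloid model, $\cosh d(\gamma(iL),z)$ is a linear function of $(\gamma(0),\gamma'(0))\in\mathbb R^8$. The route is therefore determined by the signs of at most $c(t+1)$ linear forms on $\mathbb R^8$. These have at most $c(t+1)^8$ sign patterns. ∎

**Definition 15.** Fix a configuration, a scale $n$ and a block $B$. A pair $(j,u)$, with $j\in J$ and $u$ a station, is *ready* if $\omega_j$ is $n$-clear at $u$, and each of the intervals $[u-2h,u-h]$ and $[u+h,u+2h]$ is cut by a member of $\omega_j$. In this case, let $Q(j,u)$ be the unique cell of $\omega_j$ containing $\gamma_B(u)$. It lies in $\pi_B^{-1}(u-2h,u+2h)$.

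The configuration is *$n$-good* at $B$ if its chosen cells are $n$-clear at both gates, and $Q(j,u)$ is chosen for some ready pair $(j,u)$.

Whether a configuration is $n$-good at $(x,y)$ depends only on its trace on $O(x,c_0n+L)$.

**Lemma 16.** *For $i=1,2$, let $\xi_i$ be a configuration which is $n_i$-dilute and $n_i$-good at $B$. The two may be equal. Then some component of the union of their chosen cells cuts the interval $[2h,L-2h]$ of $\gamma_B$.*

*Proof.* Let $Q=Q(j,u)$ be a chosen cell of $\xi_1$ which comes from a ready pair. We claim that $Q$ cuts $[u-2h,u+2h]$. If not, some path from $\gamma_B(u-2h)$ to $\gamma_B(u+2h)$ avoids $Q$. The convex set $Q$ contains $O(\gamma_B(u),r)$, so radial projection towards $\gamma_B(u)$ is a continuous map from $\mathbb H\smallsetminus Q$ to $\partial Q$. The projected path spans $[u-1,u+1]$. But $\partial Q$ lies in the union of the carriers in $\omega_j$, which contradicts Lemma 12.

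By Lemma 12 at the two gates, the component containing $Q$ lies in $\pi_B^{-1}(6h-1,L-6h+1)$. ∎

**Lemma 17.** *The absolute constants $\rho,h,\nu$ can be chosen so that the following holds. Let $X$ be any set of fresh blocks in a fan of $K$ routes. The probability that the random configuration is $n$-good at no block of $X$ is at most $C2^{-20|X|}$, where $C$ depends only on $M$ and $K$.*

*Proof.* If the configuration is not good at $B$, then one of the following occurs.

- (a) The chosen cells violate (i) at a gate.
- (b) The chosen cells violate (ii) at a gate.
- (c) Fewer than half of the $\nu|J|$ pairs are ready.
- (d) At least half of the pairs are ready, but none of their cells is chosen.

Counting the gates separately, there are six possibilities. Put $\eta=2^{-126}$. We show that, for every $X$, each possibility occurs at all blocks of $X$ with probability at most $C\eta^{|X|}$. This suffices. Indeed, one possibility must occur on at least a sixth of $X$, and summing over subsets gives the bound $6C(2\eta^{1/6})^{|X|}$.

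By Lemma 8(3), an interval of length $h$ is cut by at least $Dh/10$ carriers. For fixed $j$, the probability that none of them lies in $\omega_j$ is at most $\zeta=e^{-\rho h/20}$.

*Cases (b) and (d).* Condition on the labeling. By (S) and Definition 15, these events depend only on the choices of cells contained in the slab of $B$. So they are independent for different blocks of $X$. Their probabilities are at most $2c_2\alpha\rho$ and $e^{-\rho\nu/2}$ respectively. For the latter bound, note that distinct ready pairs give distinct cells.

*Case (c).* By Lemma 10, at most a quarter of the pairs violate (i). So (c) implies that at least a quarter of the pairs violate (ii) or one of the two cutting conditions. By Markov's inequality, this event has probability at most $8c_2\alpha\rho+8\zeta$. It depends only on the labels of walls whose carriers lie in the slab of $B$. So these events are again independent.

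*Case (a).* Fix the gate $u$, and put $O_B=O(\gamma_B(u),r)$. Let $\mathcal W_B$ be the set of walls whose carriers cut $[u+h,u+2h]$ on $\gamma_B$. For $B\in X$, the sets $\mathcal W_B$ are disjoint, and their carriers miss all the balls $O_{B'}$ with $B'\in X$.

Suppose that (a) holds throughout $X$. On each route, divide the blocks of $X$ into consecutive *runs* as follows. Take the first block $B$ not yet used, and a chosen cell meeting $O_B$. End the run at the last block $B'\in X$ on this route for which this cell meets $O_{B'}$. Let $w$ be the total number of runs.

Different runs on one route have different cells. Suppose that a cell is used on both $\sigma_a$ and $\sigma_{a'}$. Its block on the later route lies beyond the index $b_{aa'}$. By convexity and thinness of triangles, the cell passes within an absolute distance of the center of the triangle $xy_ay_{a'}$. By Lemma 10 there are at most $c|J|K^2$ such cells. So the runs use at least $w-C'$ distinct cells, where $C'$ depends only on $M$ and $K$.

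If $B$ is not the last block of its run, then the cell of that run spans $[u+h,u+2h]$ on $\gamma_B$, by Lemma 14(1). Hence $\omega_j\cap\mathcal W_B=\varnothing$, where $j$ is the index of that cell.

We now take a union bound. There are at most $2^{|X|}$ divisions into runs. Fix one, and condition on all labels outside $\bigcup_{B\in X}\mathcal W_B$. For each run there are at most $2|J|$ possible names of a cell on its first ball. Fix these names. The conditions $\omega_j\cap\mathcal W_B=\varnothing$ hold with probability at most $\zeta^{|X|-w}$. Given all labels, if the names specify at least $w-C'$ distinct cells, then these are all chosen with probability at most $(\rho/|J|)^{w-C'}$. The total probability is thus at most
$$(|J|/\rho)^{C'}\,\bigl(2\max\{2\rho,\zeta\}\bigr)^{|X|}.$$

Choosing first $\rho$ small, and then $h$ and $\nu$ large, gives the required bound in every case. ∎

The constants $L$ and $\Delta$ are now absolute. Fix an absolute integer $k$ such that
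$$\delta=2^{-k}\le\min\{1/(8\Delta),\,1/100\}.$$
A *team* is a $k$-tuple of configurations, and the *random team* has independent random members. At scale $n$, a team *fails* at $B$ if more than $k/10$ of its members are not $n$-good at $B$. Otherwise it *succeeds*. Specifying the offending members at each block and applying Lemma 17, we obtain
$$\Pr(\text{the random team fails at every block of }X)\le C\,2^{k|X|}\,2^{-2k|X|}=C\delta^{|X|}.\tag{$*$}$$
Here $X$ is any set of fresh blocks of a fan, and $C$ depends only on $M$ and $K$.

## 6. Periodic configurations

A configuration or a team is *periodic* if it is invariant under a finite index subgroup of $G$. The next lemma says that sufficiently unlikely local events can be avoided periodically.

**Lemma 18.** *There is $\kappa>0$, depending on $M$, with the following property. Let $(T_a)$ be a finite list of compact connected sets, where $T_a$ is covered by $\Theta_a$ unit balls, and let $\Theta\ge\max\{2,\sum_a\Theta_a\}$. Let $E_a$ be an event for teams which depends only on the traces on $T_a$. If*
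$$\sum_a\Pr(E_a)<\Theta^{-\kappa},$$
*then there is a periodic team none of whose $G$-translates lies in any $E_a$.*

*Proof.* After translating each $T_a$ together with $E_a$, we may assume that all $T_a$ meet a fixed compact set. Each has diameter at most $2\Theta$. So the entries of $v(W)$ are bounded by $e^{C\Theta}$ whenever $\overline W$ meets some $T_a$.

There are at most $C\Theta^2$ pairs of distinct walls whose carriers meet a common $T_a$. For each pair, pick a nonzero entry of $v(W)-v(W')$. The product of these entries has absolute value at most $e^{C\Theta^3}$. By Chebyshev's estimate, some prime of size at most $C\Theta^3$ does not divide it. Let $H$ be the kernel of the representation modulo this prime. Then $H$ is normal and $[G:H]\le\Theta^C$. Distinct walls whose carriers meet a common translate $gT_a$ lie in distinct $H$-orbits.

We construct the $k$ members of a random periodic team $\Xi$ independently, as follows. First label the $H$-orbits of walls independently and uniformly.

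Next we distinguish nearby cells. Fix an odd prime $p$ between $4|J|^2\Theta^2[G:H]$ and twice this number. Fix a point $o$ on no wall, and let $e_o(W)$ be the sign of the component of $\mathbb H\smallsetminus W$ containing $o$. For an $H$-invariant function $\psi:\mathcal W\to\mathbb Z/p$, put
$$\Phi(j,e)=\sum_{W\in\omega_j}\psi(W)\bigl(e(W)-e_o(W)\bigr)\in\mathbb Z/p.$$
The sum is finite, since only carriers meeting a segment from $o$ to the cell contribute. An element $g\in H$ changes $\Phi$ on the cells of $\omega_j$ by an additive constant $\chi_j(g)$, and $\chi_j:H\to\mathbb Z/p$ is a homomorphism.

Two distinct cells of $\omega_j$ which meet $gT_a$ differ on a nonempty set of walls, lying in distinct $H$-orbits. So the difference of their $\Phi$-values is a nonzero linear form in $\psi$. By Lemma 10, there are fewer than $p$ such pairs up to the action of $H$. We can therefore choose $\psi$, as a function of the labeling, so that none of these forms vanishes.

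Finally, select each element of $J\times\mathbb Z/p$ independently with probability $\rho/|J|$. Choose the cell $(j,e)$ if $(j,\Phi(j,e))$ is selected.

Let $H'$ be the intersection of the kernels of all the $\chi_j$, over all $k$ members. It depends only on the labelings, it has index at most $p^{k|J|}$ in $H$, and it preserves $\Xi$. On each set $gT_a$, the labels are independent and uniform, and given the labelings the cells are chosen independently with the correct probability.

So the conditional probability that $g^{-1}\Xi\in E_a$, given the labelings, depends only on the coset $Hg$, and its mean is $\Pr(E_a)$. As $g$ ranges over one such coset, the team $g^{-1}\Xi$ depends only on $H'g$. Hence some translate of $\Xi$ lies in some $E_a$ with probability at most
$$[G:H]\,p^{k|J|}\sum_a\Pr(E_a).$$
The factor in front of the sum is at most $\Theta^\kappa$ for a suitable $\kappa$, so this probability is less than one. ∎

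We have no control over $\kappa$, so we cannot simply apply Lemma 18 to all routes of a given length. Instead we choose several teams in succession.

**Proposition 19.** *There are periodic teams $\Xi_1,\dots,\Xi_4$, scales $n_1,\dots,n_4$ and an integer $\ell_0$ with the following properties. Every member of $\Xi_s$ is $n_s$-dilute. Every route of length $\ell_0$ has a block at which at least three of the teams succeed, each at its own scale.*

*Proof.* Suppose that $\Xi_1,\dots,\Xi_s$ have been chosen. Let $g_s(\sigma)$ be the number of blocks of a route $\sigma$ at which all of them succeed. Let $f_s(\sigma)$ be the number at which at most one of them fails. Put
$$\theta_s=\frac1\Delta-s\delta,\qquad \tau_0=1,\qquad \tau_s=\frac{\tau_{s-1}}{10(\kappa+1)\log(2\Delta)},\qquad \epsilon=\frac{\tau_4}{40(\kappa+1)}.$$
Note that $\theta_s\ge1/(2\Delta)$ for $s\le4$. Let $\mathcal R_t(x)$ be the set of routes of length $t$ starting at $x$. We arrange inductively that, for some $C$ and all $t$ and $x$,
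$$\sum_{\sigma\in\mathcal R_t(x)}\theta_s^{\,g_s(\sigma)}\le Ce^{s\epsilon t},\tag{$A_s$}$$
$$f_s(\sigma)\ge\tau_st-C\quad\text{for all }\sigma\in\mathcal R_t(x).\tag{$B_s$}$$
Both hold for $s=0$, where $g_0=f_0=t$. The required $\ell_0$ is provided by $(B_4)$.

Assume both statements for $s-1$. Let $G'$ be a finite index subgroup preserving the earlier teams, and let $V_0$ be a finite set of representatives for the $G'$-orbits in $V$. Put $\ell=Rn$, where the integer $R$ is fixed below and $n=n_s$ will be large. No constant below depends on $n$. We ask the new team to avoid three kinds of events.

1. For $x\in V_0$: in some member, the chosen cells or some $\omega_j$ have an $n$-local $m$-crowd with $m\ge n^2$ starting in $O(x,1)$.
2. For $x\in V_0$: the sum $Z(x)=\sum_{\sigma\in\mathcal R_n(x)}\theta_s^{\,g_s(\sigma)}$ exceeds $e^{s\epsilon n}$.
3. For $x\in V_0$ and $\sigma\in\mathcal R_\ell(x)$ with $g_{s-1}(\sigma)<\tau_s\ell$: the team fails at half or more of the blocks counted by $f_{s-1}(\sigma)$.

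*The size of the list.* By $(A_{s-1})$, the number of events of the third kind is at most
$$C(2\Delta)^{\tau_s\ell}e^{4\epsilon\ell}\le C\exp\Bigl(\frac{\tau_{s-1}\ell}{5(\kappa+1)}\Bigr).$$
Each event in the list depends on the traces on a connected union of at most $\ell+1$ balls of radius $cn$. Such a set is covered by $(\ell+1)e^{c'n}$ unit balls, with $c'$ absolute. Fix $R$ so that $c'\le\tau_{s-1}R/(5(\kappa+1))$. For large $n$ we may then take
$$\Theta=\exp\Bigl(\frac{\tau_{s-1}\ell}{2(\kappa+1)}\Bigr)$$
in Lemma 18. In particular, $\log\Theta$ is a constant multiple of $n$. We show that each kind of event has total probability $o(\Theta^{-\kappa})$.

*The first kind.* Lemma 13 bounds the total by $C2^{-n^2}$.

*The second kind.* Fix $K$, and expand $Z(x)^K$ as a sum over fans $\sigma_1,\dots,\sigma_K$. For a given fan, let $X$ be the set of fresh blocks at which all the earlier teams succeed. The term of this fan is at most
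$$\prod_{B\in X}\bigl(\theta_s+\mathbf 1[\text{the new team fails at }B]\bigr).$$
Multiplying out and using $(*)$, its expectation is at most $C(\theta_s+\delta)^{|X|}=C\theta_{s-1}^{|X|}$.

Put $b_1=0$ and $b_a=\max_{a'<a}b_{aa'}$. Split $\sigma_a$ at its vertex of index $b_a$ into a head and a tail $\sigma_a'$. All but at most $K$ blocks of each tail are fresh, so
$$|X|\ge\sum_ag_{s-1}(\sigma_a')-K^2.$$
For $a>1$, the head of $\sigma_a$ ends within an absolute distance of the vertex of index $b_a$ on an earlier route. By Lemma 14(3), there are at most $Cn^9$ possible heads once the earlier routes are given. Now sum over $\sigma_K,\dots,\sigma_1$ in turn, applying $(A_{s-1})$ to each tail. This gives
$$\mathbb E\,Z(x)^K\le C\bigl(n^9e^{(s-1)\epsilon n}\bigr)^K,$$
where $C$ may depend on $K$. By Markov's inequality, the events of the second kind have total probability at most $Cn^{9K}e^{-K\epsilon n}$. This is $o(\Theta^{-\kappa})$ if $K$ is large enough.

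*The third kind.* By $(*)$ for a single route and by $(B_{s-1})$, each of these events has probability at most
$$C(2\sqrt\delta)^{f_{s-1}(\sigma)}\le Ce^{-\tau_{s-1}\ell}=C\Theta^{-2\kappa-2}.$$
There are at most $\Theta$ of them.

For large $n$, Lemma 18 now provides a periodic team $\Xi_s$ all of whose translates avoid all these events. Its members are $n$-dilute. Since $G'$ preserves the earlier teams, $Z(x)\le e^{s\epsilon n}$ for every $x\in V$. Dividing routes into pieces of length $n$ gives $(A_s)$.

Let $\sigma$ be any route of length $\ell$. If $g_{s-1}(\sigma)\ge\tau_s\ell$, then $f_s(\sigma)\ge g_{s-1}(\sigma)\ge\tau_s\ell$. Otherwise $f_s(\sigma)\ge f_{s-1}(\sigma)/2$, which is at least $\tau_s\ell$ for large $n$. Dividing routes into pieces of length $\ell$ gives $(B_s)$. ∎

## 7. The embedding

We now read words off a system of surfaces, in the manner of [CW04, HW08].

*Proof of Theorem 2.* Put $N=4k$, which is absolute. List the members of the four teams in Proposition 19 as $\xi_1,\dots,\xi_N$, each with its own scale. Let $G'$ be a finite index subgroup preserving all of them. Call a block *sound* if more than $2N/3$ of the $\xi_i$ are good at it. Since $3\cdot\frac9{10}k>\frac23N$, every route of length $\ell_0$ has a sound block.

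*Step 1: the surfaces.* For a type $I$, let $Y_I$ be the union of the chosen cells of the $\xi_i$ with $i\in I$. By local finiteness and periodicity, there is $\varepsilon\in(0,1)$ such that any two disjoint chosen cells, from any of these configurations, are more than $2\varepsilon$ apart.

Working in $G'\backslash\mathbb H$, choose closed $G'$-invariant neighborhoods $U_I$ of $Y_I$ with smooth boundary. We require that $U_I$ lie in the $\varepsilon$-neighborhood of $Y_I$, that $U_I\subset\operatorname{int}U_{I'}$ whenever $I\subsetneq I'$, and that the boundaries be in general position. Call a component of $\partial U_I$ a *sheet* of type $I$, and co-orient it outwards. Distinct sheets of nested types are disjoint.

Suppose that $\xi_i$ is good at $B$ for each $i\in I$. We claim that some sheet of type $I$ cuts $[h,L-h]$ on $\gamma_B$. By Lemma 16 and the choice of $\varepsilon$, some component $U$ of $U_I$ cuts this interval. Let $\Sigma$ be the sheet through which a generic path from the first side to the second first enters $U$. The complement of $\Sigma$ has two components, one of which misses $U$. That component contains the first side. It cannot meet the second side, because $U$ separates the two. This proves the claim.

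*Step 2: the homomorphism.* Put $\ell_1=L\ell_0$. There are finitely many $G'$-orbits of sheets. The stabilizer $P$ of a sheet $\Sigma$ acts cocompactly on it, so $P$ is finitely generated and hence separable. The elements $g\in G'$ with $d(\Sigma,g\Sigma)\le2\ell_1+2$ form finitely many double cosets of $P$. So there is a finite index normal subgroup $G''$ of $G'$ such that distinct sheets in one $G''$-orbit are more than $2\ell_1+2$ apart.

Let $\Lambda$ be the graph whose vertices are the $G''$-orbits of sheets, two being adjacent when their types are not nested. Fix a point $o$ on no sheet. For $g\in G''$, take a generic path from $o$ to $go$ and record the orbits of the sheets it crosses, with signs. A generic homotopy changes this word by inserting or deleting inverse pairs, and by swapping the letters of intersecting sheets. Intersecting sheets have non-nested types. We therefore obtain a homomorphism $\phi:G''\to A(\Lambda)$.

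*Step 3: a chain of sheets.* Let $g\in G''$ and $T=\lfloor d(o,go)/\ell_1\rfloor$. We will show that $\phi(g)$ has word length at least $T$.

By slightly perturbing $[o,go]$, choose a line $\gamma$ which is followed by a route of length $T\ell_0$, and a generic path $\beta:[0,d(o,go)]\to\mathbb H$ from $o$ to $go$, such that $d(\beta(t),\gamma(t))\le1$ for all $t$. Divide the route into $T$ pieces of length $\ell_0$, and pick a sound block $B_m$ in the $m$th piece.

For each even $m$ with $0\le m\le T+1$, choose $i_m$ such that $\xi_{i_m}$ is good at each of $B_{m-1},B_m,B_{m+1}$ which is defined. This is possible because each sound block excludes fewer than $N/3$ indices. For $1\le m\le T$, put
$$I_m=\{i_m\}\ \text{ for even }m,\qquad I_m=\{i_{m-1},i_{m+1}\}\ \text{ for odd }m.$$
Consecutive types are nested. By Step 1, some sheet $\Sigma_m$ of type $I_m$ cuts $[h,L-h]$ on $\gamma_{B_m}$. By Lemma 14(1), the path $\beta$ crosses $\Sigma_m$ an odd number of times, and only during the time interval $[(m-1)\ell_1,m\ell_1]$.

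*Step 4: cancellation.* Reduce the word of $\beta$ as in Section 2.1. Call a pair of partners *long* if one is a crossing of some $\Sigma_m$ and the other is a crossing of a different sheet. We claim that there are no long pairs.

Otherwise, take a long pair with the fewest letters between its members, and suppose that it involves $\Sigma_m$. Its two sheets are distinct and lie in one $G''$-orbit, so the two crossing times differ by more than $2\ell_1$. Hence, for some $m'=m\pm1$ with $1\le m'\le T$, all crossings of $\Sigma_{m'}$ lie between them. The types $I_m$ and $I_{m'}$ are nested. By (P), every crossing of $\Sigma_{m'}$ has a partner lying between the two given letters. The number of crossings of $\Sigma_{m'}$ is odd, so one of them belongs to a long pair. This contradicts minimality.

So crossings of $\Sigma_m$ can cancel only against each other, and at least one of them survives. Thus $|\phi(g)|\ge T$.

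*Step 5: the universal target.* The group $A(\Lambda)$ is a graph product of free groups, one for each type. The group $A(\Gamma_N)$ is the graph product of the groups $\langle a_I,b_I\rangle$ over the same graph. Send the $i$th generator of type $I$ to $b_I^{-i}a_Ib_I^{i}$. This does not decrease word length in any vertex group. By the normal form for graph products [HM95], the resulting homomorphism $A(\Lambda)\to A(\Gamma_N)$ does not decrease word length either.

The composite $G''\to A(\Gamma_N)$ therefore sends $g$ to an element of length at least $d(o,go)/\ell_1-1$. So it is a quasi-isometric embedding. Its kernel is finite, and hence trivial, because $G$ is torsion-free. ∎

## 8. Linear groups, braid groups and cube complexes

*Proof of Corollary 3.* We may assume that the manifold is orientable. By prime decomposition and geometrization, its group is a free product of finitely many groups, each of which is finite, infinite cyclic, or a convex cocompact Kleinian group [AFW15]. A convex cocompact Kleinian group is isomorphic to a subgroup of a cocompact one [Br86].

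By Selberg's lemma and Theorem 2, each factor thus has a finite index normal subgroup which embeds in $A(\Gamma_N)$. Consider the kernel of the map to the product of the resulting finite quotients. By the Kurosh subgroup theorem, it embeds in a free product of finitely many copies of $A(\Gamma_N)$. Such a free product embeds in $A(\Gamma_N)*\mathbb Z$. ∎

*Proof of Corollary 4.* The group $A(\Gamma_N)$ embeds in some $SL_d(\mathbb Z)$ by [HsW99], and in some pure braid group by [KK15]. ∎

*Proof of Corollary 5.* We use the notation of Section 7, and let $d=N(N+1)/2$ be the number of types. The sheets of each type are disjoint, so they are dual to a tree on which $G''$ acts. By Step 3, at least $d(o,go)/\ell_1-1$ sheets separate $o$ from $go$. So the orbit map to the product of these trees is proper. Since $G''$ is torsion-free, the action is free.

Now retain only the sheets which cut the interval $[h,L-h]$ of some block. These include all the sheets $\Sigma_m$ of Step 3. The stabilizer of a retained sheet is finitely generated, and its limit set is not the whole sphere. By the tameness and covering theorems it is quasiconvex [AFW15].

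The action of $G''$ on the cube complex dual to the retained sheets is therefore cocompact, and it is proper by the separation estimate above [Sa97, HrW14]. Sheets of the same type do not cross, so the dimension is at most $d$. ∎
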